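# The affine scaling method takes exponentially many steps from the analytic center

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the affine scaling method for linear programming is not a polynomial-time algorithm. For every large even $n$, we construct a linear program with $n$ variables and encoding length polynomial in $n$ on which the method, started at the analytic center, needs $2^{n/2-2}$ iterations to come within one unit of the optimal value. The result covers short steps, long steps with any fixed fraction, and adaptive rules. We view the method as a discretized Newton flow and describe each step exactly in terms of the gradient of the logarithmic barrier. In these coordinates the discretization errors have a definite sign, and we use them to operate a binary counter.

## I. Introduction

We study the worst-case complexity of affine scaling, the simplest interior point method for linear programming. The method was introduced by Dikin in 1967 [2] and rediscovered [3], [4] after the work of Karmarkar [5]. It was the basis of early large-scale implementations [6]. Its convergence theory is well developed [7], but whether it runs in polynomial time has, to our knowledge, been open since the 1980s.

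Megiddo and Shub [8] gave evidence for a negative answer: trajectories that start sufficiently close to the boundary can follow a long simplex path. This does not address a well-centered starting point. The continuous trajectory that leaves the analytic center is the central path [9], which can be followed in polynomial time. A lower bound from this point must therefore come from the errors made by the method itself.

Dhingra, Khong, and Jovanović [1] analyze a Newton flow for composite optimization by following the gradient, whose evolution does not depend on conditioning. They handle finite displacements by replacing the Hessian with an exact symmetric secant matrix. We apply these two ideas to the logarithmic barrier. The difference between the secant matrix and the Hessian then produces a nonnegative error in the reciprocal of every slack.

We design a linear program in which these errors accumulate in a controlled way. They first drive the iterates from the center to the boundary. They then hold the bits of a Klee–Minty cube in place, so that the bits can change only in the order of a binary counter.

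Section II defines the method and reviews what is known. Section III constructs the linear program, and Section IV describes how the iterates move along its boundary. Section V proves the lower bound. Section VI relates it to other work, and Section VII closes the paper.

## II. Problem formulation and background

We consider the linear program
$$
\text{maximize}\ \ c^Tx\qquad\text{subject to}\ \ Ax\le b, \tag{1}
$$
where $A\in\mathbb R^{m\times n}$ and the feasible set is bounded with nonempty interior. Constraint $a$ has slack $s_a=(b-Ax)_a$ and *weight* $\mu_a=1/s_a$. The analytic center minimizes the barrier $\phi(x)=-\sum_a\log s_a$. The affine scaling iteration, carried out in exact arithmetic, is
$$
x^{k+1}=x^k+\tau_k\,(\nabla^2\phi(x^k))^{-1}c,\qquad \tau_k>0. \tag{2}
$$
We often omit $k$ and mark the next iterate by a superscript $+$. The relative change of a slack is $\rho_a=(s_a-s_a^+)/s_a$.

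**Assumption 1.** There are constants $\alpha\in(0,1)$ and $\beta\in(0,1]$ such that every step satisfies $\max_a\rho_a\le\alpha$ and $\|\rho\|_2\ge\beta$.

**Assumption 2.** Every slack at $x^0$ is within a factor of two of its value at the analytic center.

### A. Background

*1) Step size rules:* The short-step rule $\|\rho\|_2=\alpha$ and the long-step rule $\max_a\rho_a=\alpha$ both satisfy Assumption 1. Written in the variable $s$, problem (1) is in standard form and (2) is the primal affine scaling method. Our results thus apply to both its primal and dual versions. Positive scalings of $c$ or of individual constraints do not change the iterates produced by these rules.

*2) Newton flows and secant matrices:* The flow $\dot x=(\nabla^2\phi)^{-1}c$ satisfies $\nabla\phi(x(t))=\nabla\phi(x(0))+tc$; see [9]. This is the counterpart of the exact decay law for the gradient in [1]. For a finite step,
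$$
\nabla\phi(x^+)-\nabla\phi(x)=A^T\operatorname{diag}(\mu_a\mu_a^+)A\,(x^+-x).
$$
The next lemma compares this secant matrix with the Hessian $A^T\operatorname{diag}(\mu_a^2)A$.

**Lemma 1.** Let $C=1/(1-\alpha)$ and $p_a=\mu_a\rho_a$. Then
$$
A^Tp=\tau c,\qquad c^T(x^+-x)=\|\rho\|_2^2/\tau, \tag{3a}
$$
$$
\mu_a^+=\frac{\mu_a^2}{\mu_a-p_a}=\mu_a+p_a+e_a,\qquad e_a:=\frac{p_a^2}{\mu_a-p_a}\ge0, \tag{3b}
$$
$$
p_a\le\mu_a,\qquad \mu_a^+\le C\mu_a,\qquad p_a\le\mu_a^+-\mu_a\le C\max\{p_a,0\}. \tag{3c}
$$

*Proof:* Since $p=\operatorname{diag}(\mu_a^2)A(x^+-x)$, iteration (2) gives $A^Tp=\tau c$. Multiplying by $x^+-x$ gives the second identity in (3a). The remaining statements follow from $\mu_a^+=\mu_a/(1-\rho_a)$ and $\rho_a\le\alpha$. ∎

### B. Existing results

*1) Upper bounds:* The long-step method converges without nondegeneracy assumptions when $\alpha\le2/3$ [10]. For $\alpha=0.999$ it can fail to reach the optimum of a degenerate problem from a special starting point [11]. Polynomial bounds are known for other algorithms, including path-following methods [12] and a primal-dual form of affine scaling [13].

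*2) Lower bounds:* Exponential iteration counts for path-following methods have been obtained with exponentially many constraints [14] or with coefficients of exponential encoding length [15], [16]. These counts are polynomial in the input size. The long trajectories of [8] start close to the boundary.

## III. A linear program that implements a counter

In this section, we define the program and compute the multipliers that govern the iteration. Throughout, $d$ is an integer that is sufficiently large in terms of $\alpha$ and $\beta$. We write $X\lesssim Y$ for $X\le2^{O(d)}Y$.

### A. Construction

Let
$$
K=2^{d^2},\quad G=K^3,\quad r=d^{10},\quad R=dr,\quad V=K^{13R},\quad H=2^{d^{15}},\quad P=d^{17}.
$$
For $1\le i\le d$, let $Q_i=G^{2ri}$ and $q_i=3^{d+1-i}$. Let $q_0=2-\sum_{i=1}^dq_i$. For $|j|\le R$, let
$$
\xi_j=\operatorname{sign}(j)\,(1-K^{-2|j|}),\qquad \gamma_j=(-1)^jK^{R-|j|}.
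$$
Finally, let $\xi_{\pm(R+1)}=\pm(1+K^{-2R})$ and $\gamma_{\pm(R+1)}=\gamma_R$.

The program has $n=2d+4$ variables, grouped in pairs. For $1\le i\le d$, *bit* $i$ has variables $(v_i,w_i)$ and constraints
$$
\sigma v_i-v_{i-1}+jw_i\le4^iV+j^2\quad(\sigma=\pm1,\ 0\le j\le r),\qquad 0\le w_i\le2r. \tag{4}
$$
The constraints $(\sigma,0),\dots,(\sigma,r)$ form *side* $\sigma$ of the bit.

The *clock* has variables $(u,v_0)$ and constraints
$$
u+\xi_jv_0-\gamma_j\sum_{i=1}^dQ_iw_i\le V\xi_j^2\quad(|j|\le R+1),\qquad u\ge-2V. \tag{5}
$$
We call the last of these the floor.

The *starter* has variables $(\bar v,\bar w)$ and constraints
$$
-\bar v+j\bar w+V^{-2}\sum_{i=0}^dq_iv_i\le j^2\quad(0\le j\le P),\qquad 0\le\bar w\le2P,\qquad \bar v\le2P^2. \tag{6}
$$
We call the last of these the ceiling. We also add $P^{45}$ copies of the redundant constraint $\bar v\le P^{25}$. The objective is
$$
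c^Tx=u-v_d+V^2\bar v+H^{2d}\bar w. \tag{7}
$$

Constraints (4) and (5) are the *main* constraints. The *credit* of a side of a bit is the sum of its $r+1$ weights.

A bit can change sides only after its credit is used up. Each change sets the clock in motion, and the clock pushes every $w_i$ back and forth. The errors $e_a$ made during this motion replenish the credits, more so for the higher bits. The starter creates the initial credits.

### B. Bases and multipliers

We arrange the nonredundant constraints of each block in a cycle:

- bit $i$: $\ w_i\ge0,\ (+,0),\dots,(+,r),\ w_i\le2r,\ (-,r),\dots,(-,0)$;
- clock: floor, $-R-1,\dots,R+1$;
- starter: $\ \bar w\ge0,\ 0,\dots,P,\ \bar w\le2P$, ceiling.

**Lemma 2.** On the feasible set, all variables are $\lesssim V$ in absolute value. Some feasible point has all slacks at least $1/2$. At any feasible point, two constraints of one cycle with slacks below $1/2$ are neighbors.

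The proof is in Appendix A. A *basis* consists of two neighbors from each cycle. Its multiplier vector $y$ is supported on the basis and solves $A^Ty=c$. These equations determine $y$ uniquely, in the following order.

*1) Starter:* Let $\chi=0$ if the ceiling is basic and $\chi=1$ otherwise. The multipliers of constraints $0,\dots,P$ sum to $-\chi V^2$. When basic, the ceiling and $\bar w\le2P$ have positive multipliers, and $\bar w\ge0$ has a negative one.

*2) Sides of the bits:* The basis meets exactly one side $\sigma_i$ of bit $i$. Let $h_i$ be the sum of the multipliers on that side, and set $h_{d+1}=-1$. The equation for $v_i$ reads
$$
\sigma_ih_i=h_{i+1}+\chi q_i. \tag{8}
$$
Define the integer $f=h_1+\chi q_0$. If $\chi=0$, then $h_i=-\sigma_i\cdots\sigma_d$ and $f=h_1=\pm1$. If $\chi=1$, induction gives $1\le\sigma_ih_i\le\frac32q_i$, and hence $h_i\le h_{i+1}+q_i$. In this case $f=1$ when all $\sigma_i=+1$, and $f\le-1$ otherwise.

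*3) Clock:* Its equations are $\sum_j\xi_jy_j=f$ and $\sum_jy_j-y_{\rm floor}=1$. Define $g=\sum_j\gamma_jy_j$. We describe the case $f\ge1$; the case $f\le-1$ follows from the symmetry $j\mapsto-j$. If $\{j,j+1\}$ is basic, then
$$
y_j=\frac{\xi_{j+1}-f}{\xi_{j+1}-\xi_j},\qquad y_{j+1}=\frac{f-\xi_j}{\xi_{j+1}-\xi_j}. \tag{9}
$$
This has the following consequences.

- If $j<R$, then $y_j<0$ and $1\le y_{j+1}\le K^2|y_j|$.
- If $-R\le j<R$, then $g$ has sign $(-1)^{j+1}$ and $|g|=|\gamma_jy_j|+|\gamma_{j+1}y_{j+1}|$. For $f=1$, the second term is at least $K$ times the first.
- If $j=-R-1$ or $j=R$, then $g=\gamma_R=\pm1$. For $j=R$ and $f=1$, both multipliers equal $1/2$.

If the floor and constraint $\pm(R+1)$ are basic, then $y_{\pm(R+1)}=\pm f/\xi_{R+1}$ and $y_{\rm floor}=y_{\pm(R+1)}-1$. Thus $y_{\rm floor}<0$ when $|f|=1$. In all cases, $|g|\ge1/2$.

*4) Individual constraints of the bits:* The equation for $w_i$ has right-hand side $Q_ig$. If $g>0$, we denote the sequence $w_i\ge0,\ (\sigma_i,0),\dots,(\sigma_i,r),\ w_i\le2r$ by $a_0,\dots,a_{r+2}$. If $g<0$, we use the reverse order. Let $F=Q_i|g|$, which is much larger than $r|h_i|$. If $\{a_j,a_{j+1}\}$ is basic, then
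$$
-2F\le y_{a_j}\le-F/2,\qquad F/2\le y_{a_{j+1}}\le2F, \tag{10}
$$
with two exceptions: $y_{a_1}=h_i$ when $j=0$, and $y_{a_{r+1}}=h_i$ when $j=r+1$.

For each step, we fix a basis that contains every constraint of weight greater than $2$ at the current iterate. Lemma 2 guarantees that one exists. From now on, $y$, $\chi$, $\sigma_i$, $h_i$, $f$, and $g$ refer to this basis.

**Lemma 3.** Basic multipliers satisfy $|y_a|\ge1/H$, and main multipliers satisfy $|y_a|\le H$. For every basis $B$, the absolute values of the entries of $AA_B^{-1}$ sum to at most $H$. All initial weights are at most $H$, and every step satisfies $\|p-\tau y\|_1\le H$.

*Proof:* The formulas above show that the main multipliers are at most $H$ in absolute value and that no basic multiplier vanishes. The entries of $A$ are multiples of $V^{-2}$ bounded by $V$, and $c$ is integral. Cramer's rule therefore bounds the entries of $A_B^{-1}$, and the reciprocals of nonzero multipliers, by $2^{O(d^{14})}$.

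A nonbasic constraint has $|p_a|=\mu_a^2|s_a-s_a^+|\le2^{O(d^{13})}$. Since $A^T(p-\tau y)=0$, the bound on $p-\tau y$ follows.

The weights at the analytic center satisfy $\sum_a\mu_as_a(x)=m$ for all $x$. By Lemma 2 they are at most $2m$, so the initial weights are at most $4m$. ∎

## IV. Motion of the iterates along the boundary

We consider only the steps $k<N:=2^d$. An *interval* is a set of consecutive steps, and the *duration* of a set of steps is the sum of their $\tau_k$. A quantity is *negligible*, written $\mathrm{negl}$, if it is at most $H^{O(1)}$. It is *large* if it is at least $H^{d-O(1)}$. The constants in these exponents are absolute.

Let $\Delta=H^2$. By (3c) and Lemma 3, the increase $\delta$ of a sum of weights $\sum_{a\in S}\mu_a$ over an interval satisfies
$$
\sum_k\tau_k\sum_{a\in S}y_a-\Delta\ \le\ \delta\ \le\ C\sum_k\tau_k\sum_{a\in S}\max\{y_a,0\}+\Delta. \tag{11}
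$$

We use two further facts repeatedly. First, steps of negligible total duration change the main weights by negligible amounts. Second, *the steps at which some basic weight is negligible have negligible duration*, because $\tau/H\le\tau|y_a|\le H\mu_a^2+H$ for basic $a$.

A step is *minor* if some basic weight is at most $10C\Delta$. A property holds *essentially always* if the steps at which it fails have negligible duration.

Finally, let $X$ be a nonnegative combination of weights, so that $X^+\le CX$. If $\ell$ steps of an interval are set aside, then up to the end of the interval
$$
X\le C^\ell\,\big(\text{initial value of }X+\text{sum of its increases in the other steps}\big). \tag{12}
$$

### A. Upper bounds on the weights

**Lemma 4.** Let $a$ be a main constraint with $y_a\le0$ essentially always on an interval, and let $\mu^0$ be its initial weight. After at most $2d$ steps are set aside, $\sum\tau|y_a|\le9d\mu^0+\mathrm{negl}$.

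*Proof:* Let $\omega=\tau|y_a|$ when $y_a\le0$, and $\omega=0$ otherwise. Define a nonincreasing sequence by $z^+=z^2/(z+\omega)$, starting from $\mu^0$. This map is increasing and $1$-Lipschitz in $z$. Also, (3b) is $C^2$-Lipschitz in $p_a$ for $p_a\le\alpha\mu_a$. Lemma 3 thus gives $\mu_a\le z+\mathrm{negl}$. The steps with $z<1$ contribute a negligible amount, so we consider those with $z\ge1$.

Fix $\zeta\le2\mu^0$. Each step with $\omega>\zeta\ge2z$ at least squares the ratio $z/\zeta\le1/2$. Since $\zeta\le2C^NH<2^{4^d}$, there are at most $2d$ such steps. We set aside those for $\zeta=2\mu^0$.

A remaining step with $\omega\ge4z$ has $\omega\in(\zeta,2\zeta]$ for some $\zeta=2^{-l}\mu^0$ with $l\ge0$. Then $\zeta\ge2z$, so these steps contribute at most $8d\mu^0$. A step with $\omega<4z$ decreases $z$ by at least $\omega/5$, so these contribute at most $5\mu^0$. ∎

**Lemma 5.** Let $a_0,\dots,a_J$ be main constraints whose weights are at most $X$ at the start of an interval. Suppose that, essentially always, $y_{a_0}\le0$ and
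$$
y_{a_{j-1}}\le0,\quad y_{a_j}\le K^2|y_{a_{j-1}}|\qquad\text{whenever }j\ge1\text{ and }a_j\text{ is basic}.
$$
Then these weights remain at most $G^J(X+\mathrm{negl})$.

*Proof:* Let $X_j$ be the largest value of $\mu_{a_j}$. By (11), $X_0\le X+\mathrm{negl}$. A maximal subinterval on which $a_j$ is basic starts with $\mu_{a_j}\le\max\{X,2C\}$. On it, Lemma 4 for $a_{j-1}$ and (12) give
$$
X_j\le C^{2d}\,(X+9dCK^2X_{j-1}+\mathrm{negl}).
$$
The negligible term does not depend on $j$, and the claim follows by induction. ∎

### B. Order and length of the steps

**Lemma 6.** Let $a_0,\dots,a_J$, with $J\ge3$, be consecutive constraints of a cycle. Suppose that at every step of an interval $I$:

(i) one of $a_1,\dots,a_{J-1}$ has weight greater than $3C\Delta$;

(ii) if $\{a_j,a_{j+1}\}$ is basic, then $y_{a_j}<0$ unless $j=J-1$, and $y_{a_{j+1}}>0$ unless $j=0$.

Then $I$ contains disjoint subintervals $I_j$, called *stays*, whose indices are consecutive and increasing. They have the following properties.

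- On $I_j$, the weights of $a_j$ and $a_{j+1}$ exceed $\Delta$. All steps outside the stays are minor.
- Unless $I_j$ begins with $I$, it begins with $\mu_{a_{j+1}}\le2C\Delta$.
- Unless $I_j$ ends with $I$, we have $j<J-1$, and $\mu_{a_j}\le2\Delta$ after its last step.

*Proof:* At the start of $I$, either one constraint or two neighbors have weight above $2\Delta$.

Suppose that only $a_j$ does, so that $0<j<J$. Continue until $\mu_{a_{j+1}}>2\Delta$. While $a_j$ is basic, (ii) and (11) keep $\mu_{a_{j-1}}\le3\Delta$. After each of these steps, $\mu_{a_{j+1}}\le2C\Delta$, and every constraint other than $a_j$ and its neighbors has weight at most $2C$. By (i), $\mu_{a_j}$ therefore stays above $3C\Delta$. These steps are minor, and they lead to the second case.

Suppose that both $a_j$ and $a_{j+1}$ have weight above $2\Delta$. Let $I_j$ last until $\mu_{a_j}\le2\Delta$. The weight of $a_{j+1}$ stays above $\Delta$, by (ii) and (11) if $j>0$, and by (i) if $j=0$. If $j=J-1$, condition (i) prevents the stay from ending. Otherwise, when it ends we are in the first case with index $j+1$. ∎

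**Lemma 7.** Consider an interval of large duration $D$ on which the basis is constant, all basic weights exceed $\Delta$, and the basic multipliers of the starter are positive. Then one of its steps has $\tau\ge D/d^2$.

*Proof:* If $|\rho_a|\le1$ for all basic $a$, the basic slacks change by at most $1/\Delta$. By Lemma 3, the nonbasic part of $\rho$ then has norm at most $2/H$. Hence every step has a basic constraint with $|\rho_a|\ge\beta':=\beta/(2\sqrt n)$.

Let $\bar\tau$ be the largest step size. Take such a constraint $a$ at the step during which the elapsed duration reaches $D/2$. At that step,
$$
\mu_a\le(\bar\tau|y_a|+H)/\beta'.
$$
If $y_a>0$, then (11) gives $\mu_a\ge y_a(D/2-\bar\tau)-\Delta$. If $y_a<0$, then Lemma 4, applied from this step on, gives $D/2\le2d\bar\tau+9d\mu_a/|y_a|+\mathrm{negl}$. In both cases, $D\le O(d^{3/2})\bar\tau+\mathrm{negl}$. ∎

## V. An exponential lower bound

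We now show that the iterates initialize the counter and then increment it one unit at a time.

Let $\bar k$ be the first index at which the ceiling and $\bar w\le2P$ both have weight above $2\Delta$. Until Section V-C we assume that $\bar k<N$. By (11), both weights then stay above $\Delta$, so $\chi=0$ from $\bar k$ on. The weight of $\bar w\ge0$ never exceeds $2\Delta$. Hence every step before $\bar k$ with $\chi=0$ is minor.

Let $M_i$ be the credit of side $\sigma_i$ of bit $i$. For the clock, define
$$
\theta=\sum_{|j|\le R+1}\mu_j,\qquad W=\sum_{|j|\le R+1}|\gamma_j|\,\mu_j\ \ge\ \theta.
$$
An index $k\ge\bar k$ is *ready* if:

- $M_i>10C\Delta$ for all $i$, and $M_i\ge\theta/K$ whenever $h_i=-1$;
- the clock constraints $-fR$ and $-f(R+1)$ have weights above $2\Delta$.

Its *count* is $\nu=\sum_{i:\,h_i=1}2^{i-1}$.

### A. Initialization

**Lemma 8.** The steps before $\bar k$ have large duration.

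The proof is in Appendix B.

**Proposition 9.** The index $\bar k$ is ready with count $0$. At $\bar k$, the quantity $\theta$ is large and every weight in bit $i$ is $\lesssim Q_iW$.

*Proof:* Let $\Delta_1$ be $\Delta$ plus the duration of all minor steps. This quantity is negligible. Call a bit *settled* once the credit of its side $+$ has exceeded $2\Delta_1$. Since $h_i\ge1$ when $\chi=1$ and $\sigma_i=+1$, a settled bit keeps credit above $\Delta_1$ up to $\bar k$. Let $\hat k$ be the first index at which all bits are settled, or $\bar k$ if that comes first.

Before $\hat k$, any step with all $\sigma_i=+1$ has a negligible basic weight. So, essentially always, $\chi=1$, some $\sigma_i=-1$, and $f\le-1$. By (9), Lemma 5 applies to the clock constraints $R+1,R,\dots,-R+1$. Their weights remain negligible, because $G^{2R}\le H$. The clock's basic pair is therefore essentially always $\{-R-1,-R\}$ or $\{\text{floor},-R-1\}$. On both pairs, $g$ has the sign of $\gamma_R$.

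Since $h_i<0$ when $\chi=1$ and $\sigma_i=-1$, estimate (10) now lets us apply Lemma 5 to side $-$ of every bit. Those weights remain negligible as well. Thus the steps before $\hat k$ have negligible duration, and all main weights are negligible at $\hat k$. By Lemma 8, $\hat k<\bar k$.

From $\hat k$ to $\bar k$, all $\sigma_i=+1$, and essentially always $\chi=f=1$. Lemma 5 keeps the weights of the clock constraints $-R-1,\dots,R-1$ negligible, and (11) does the same for the floor. Hence $\{R,R+1\}$ is essentially always basic.

Let $t$ be the duration of this interval, which is large. By (11), at $\bar k$ we have
$$
\mu_R,\mu_{R+1}\ge t/3,\qquad \theta\le2Ct,\qquad M_i\ge t/2,
$$
and every weight in bit $i$ is at most $3CQ_it$. At $\bar k$ we also have $\chi=0$, so all $h_i=-1$ and $f=-1$. ∎

From $\bar k$ on, the floor has a nonpositive multiplier and is essentially never basic. At every other clock pair, (9) gives $\sum_jy_j=1$ and $\sum_j|\gamma_j|y_j\ge|g|/2$. Thus, over any interval after $\bar k$,
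$$
\text{increase of }\theta\ge\sum\tau-\mathrm{negl},\qquad \text{increase of }W\ge\tfrac12\sum\tau|g|-\mathrm{negl}. \tag{13}
$$
In particular, $\theta$ remains large. The multipliers in bit $i$ are at most $2Q_i|g|$, so (11), (13), and Proposition 9 give
$$
\mu_a\lesssim Q_iW\qquad\text{for every constraint }a\text{ of bit }i\text{ and all }k\ge\bar k. \tag{14}
$$

### B. One increment of the counter

Suppose that $f=1$ on an interval after $\bar k$, and apply Lemma 6 to the clock constraints floor, $-R-1,\dots,R+1$. A *window* is a stay at a pair $\{j,j+1\}$ with $-R\le j<R$ that neither begins nor ends with the interval. On a window, $g$ is constant. Its sign alternates from one window to the next.

The next lemma shows that discretization errors replenish the credit of a bit.

**Lemma 10.** Consider two successive windows and the steps between them, and let $\theta'$ be the initial value of $\theta$. Suppose that all bits keep their sides and have credit above $8C\Delta$. Suppose also that $M_i\ge M$ throughout, where $M$ is large. Then at one of these steps,
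$$
M_i\ge\min\{G^{11}M,\ Q_i\theta'\}.
$$

*Proof:* By (10), Lemma 6 applies to every bit in each window. Let $I_0,\dots,I_{r+1}$ denote the stays of bit $i$ in a given window.

*Case 1: in one of the windows, $I_{r+1}$ is not reached.* Let $\{j,j+1\}$ be the clock pair of this window, and let $W_0$ be the initial value of $W$. At the start, $W_0=|\gamma_j|\mu_j+\mathrm{negl}$, and at the end $\mu_j$ is negligible. Since $|g|\ge K|\gamma_jy_j|$, inequality (11) gives $\sum\tau|g|\ge KW_0/2$ over the window.

On $I_0$ we have $y_{a_0}\le-Q_i|g|/2$. By Lemma 4 and (14), $\sum\tau|g|\lesssim W_0$ there once $2d$ steps are set aside. Each step increases $W$ by at most $C\tau|g|+\mathrm{negl}$, so (12) gives $W\lesssim W_0$ at the end of $I_0$. By (13), $\sum\tau|g|\lesssim W_0$ over all of $I_0$.

The stays $I_1,\dots,I_r$ therefore contribute at least $KW_0/4$, and one of their steps has $\tau|g|\ge KW_0/(4N)$. On these stays, (3c) and (10) imply
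$$
\tau F\le3M_i. \tag{15}
$$
At that step, $M_i\ge Q_iKW_0/(12N)\ge Q_i\theta'$.

*Case 2: $I_{r+1}$ is reached in both windows.* The first window ends with all but a negligible part of the credit on $a_{r+1}$. The steps between the windows are minor, and the order of the constraints is then reversed. So the second window starts with a large weight on $a_1$. Its stays $I_2,\dots,I_r$ are therefore all present, and none of them begins or ends with the window.

From the start of $I_2$ to the start of $I_{r+1}$, each step is minor or satisfies (15). By (3b), each therefore satisfies
$$
M_i^+\ge(1-N^{-2})M_i+\sum_ae_a, \tag{16}
$$
where the sum runs over side $\sigma_i$.

All bits together have at most $d(r+2)$ stays in the window. Hence at least $r/3$ of $I_2,\dots,I_r$ contain at most $2d$ first steps of stays. Fix such a stay $I_j$, and let $M'$ be its initial credit. The weight of $a_j$ falls from $M'-\mathrm{negl}$ to a negligible value, so $I_j$ has duration at least $M'/(3F)$.

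The steps of $I_j$ that lie in a stay of every bit form at most $2d+1$ intervals with constant basis, and the other steps are minor. One of these intervals has duration at least $M'/(12dF)$. Lemma 7 gives a step with $\tau F\ge M'/(12d^3)$. At this step,
$$
p_{a_{j+1}}\ge\frac{M'}{25d^3},\qquad e_{a_{j+1}}\ge\frac{M'^2}{625\,d^6M_i},\qquad M_i\ge(1-1/N)M'.
$$
By (16), the credit at the end of $I_j$ is at least $(1+d^{-7})M'$. All remaining steps together cost a factor of at most two. Thus the credit at the start of $I_{r+1}$ is at least $\frac12(1+d^{-7})^{r/3}M\ge G^{11}M$. ∎

**Proposition 11.** Let $k$ be ready with count $\nu<2^{d-1}-1$. Then bit $d$ keeps its side, with credit above $8C\Delta$, either for all remaining indices below $N$ or up to a ready index with count $\nu+1$. Such an index is at least $k+2R$.

*Proof:* By symmetry, let $f=1$. All estimates below also hold for an interval that is cut short at $N$.

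*The clock crosses its chain.* Follow the iteration while all credits exceed $8C\Delta$, up to the first step at which $\mu_{R+1}>2\Delta$. The sides are constant, so $f=1$. By Lemma 6, the clock has stays at $\{j,j+1\}$ for $j=-R-1,\dots,R$, in this order.

By (9), Lemma 4, and (12), $\theta$ grows by a factor of at most $G$ from the start of one stay to the start of the next. By (11), a stay lasts at most $2\theta/y_{j+1}$, with $\theta$ evaluated at its end. In the first three stays, $y_{j+1}\ge K^{2R-4}$. Together they last at most $G^{-9}$ times the value of $\theta$ at $k$.

For $0\le l\le R$, let $k_l$ be the first step of the stay at $\{2l-R,\,2l-R+1\}$. Let $\theta_l$ and $\pi_{i,l}$ be the values of $\theta$ and $M_i/\theta$ at $k_l$. There are two windows between $k_l$ and $k_{l+1}$, and $\theta_{l+1}\le G^2\theta_l$.

During this period, a bit with $h_i=1$ loses at most $\Delta$ of its credit. By (13), a bit with $h_i=-1$ loses at most $2G^2\theta_l$. For $l=0$, it loses at most $G^{-8}\theta_0$. Whenever the credit at $k_l$ is large and at least twice this loss, Lemma 10 gives
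$$
\pi_{i,l+1}\ge\min\{G^8\pi_{i,l},\ Q_i/G^3\}. \tag{17}
$$

We apply this by induction on $l$, for all bits at once.

- If $h_i=-1$, readiness gives $\pi_{i,0}\ge G^{-2}$. Hence (17) holds for $l=0$, and $\pi_{i,l}\ge G^6$ for all $l\ge1$. So (17) holds for every $l$.
- If $h_i=1$, the credit stays above $9C\Delta$. By (9) and (11), the first window lasts at least $2K^{-2R}\theta_0$. Hence $\pi_{i,1}\ge G^{-R}$, and (17) holds for all $l\ge1$.

No credit falls to $8C\Delta$. Since $Q_i\le G^{2R}$, at the index $k_R\ge k+2R$ we obtain
$$
M_i\ge Q_i\theta_R/G^3\qquad\text{for all }i. \tag{18}
$$

*One bit changes sides.* Let $i^*$ be the smallest index with $h_{i^*}=-1$. The assumption on $\nu$ gives $i^*<d$. Set $X=G^{r+1}Q_{i^*}\theta_R$. Follow the iteration from $k_R$ until the opposite side of bit $i^*$ has credit above $10C\Delta$, or until the elapsed duration exceeds $GX$.

The steps at which this opposite side is basic are minor. Bits $i>i^*$ keep their sides, because (18) gives them credit at least $G^{r-4}X$. Bits $i<i^*$ keep theirs, because $h_i=1$ except at minor steps.

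By (18), a duration of at least $\theta_R$ elapses before the opposite side is first basic. Until then, the clock constraints $R$ and $R+1$ have multipliers $1/2$, so both weights become large. They remain large afterwards. Thus $g=\gamma_R$ throughout, and each step increases $\theta$ by at most $C\tau+\mathrm{negl}$.

At $k_R$ we have $W\le2\theta_R$. By (14) and Lemma 5, the weights of $a_1,\dots,a_{r+1}$ on the original side of bit $i^*$ stay below $X$. We bound the duration according to the basic pair of this bit.

- At $\{a_0,a_1\}$, apply Lemma 4 to $a_0$, whose initial weight is below $X$.
- At $\{a_j,a_{j+1}\}$ with $1\le j\le r$, inequalities (3c) and (10) give $\tau\le X$.
- At $\{a_{r+1},a_{r+2}\}$, the steps are minor until $\mu_{a_{r+2}}>2\Delta$. From then on $a_{r+2}$ is always basic, so $y_{a_{r+1}}\in\{0,-1\}$. Apply Lemma 4 to $a_{r+1}$.

After $4d$ steps are set aside, the duration is thus $\lesssim X$. By (12), $\theta\lesssim X$. By (13), the entire duration $D$ is $\lesssim X$. The threshold $GX$ is not reached, so the interval ends with bit $i^*$ on its opposite side.

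At this index, bits $i>i^*$ have credit at least $\theta$. Bits $i<i^*$ have credit at least $\theta_R+D-\mathrm{negl}\ge\theta/(2C)$. By (8), the change of side reverses $h_1,\dots,h_{i^*}$ and $f$. The index is therefore ready, with count $\nu+1$. ∎

### C. Main result

**Theorem 12.** There is a family of linear programs (1) with integer data, $n=2d+4$ variables, and encoding length polynomial in $d$ that has the following property. For all $\alpha\in(0,1)$ and $\beta\in(0,1]$, and all sufficiently large $d$, every run of (2) that satisfies Assumptions 1 and 2 obeys
$$
c^Tx^\star-c^Tx^k\ge1\qquad\text{for all }k<2^d,
$$
where $x^\star$ is an optimal solution.

*Proof:* We first show that the optimality gap for (4)–(7) is at least $1/(2\Delta)$.

Suppose that $\bar k$ has not been reached. Then the ceiling or $\bar w\le2P$ has slack at least $1/(2\Delta)$. Replacing $(\bar v,\bar w)$ by $(2P^2,2P)$ preserves feasibility and gains at least this amount.

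Suppose that $\bar k\le k<N$. By Propositions 9 and 11, the count starts at zero and each increment takes at least $2R$ steps. So the count stays below $2^{d-1}-1$, and some constraint on side $+$ of bit $d$ has slack below $1/2$. By Lemma 2, all slacks on side $-$ are at least $1/2$. Decreasing $v_d$ by $1/2$ preserves feasibility, since $q_d>0$, and gains $1/2$.

It remains to multiply the objective by $2\Delta$ and the constraints by $V^2$. This makes the data integral and does not change the admissible runs. The number of constraints and the lengths of all coefficients are polynomial in $d$. ∎

**Remark 1.** The slacks of (4)–(6) at the analytic center are at least $1/(2m)$. Rounding the center thus gives a rational starting point of polynomial length that satisfies Assumption 2. After each constraint is divided by its initial slack, Theorem 12 applies to the customary all-ones starting point of the standard form.

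**Remark 2.** Dikin's original rule $\|\rho\|_2=1$ is covered by listing every constraint twice. This preserves the analytic center and the search direction, and it turns the rule into $\|\rho\|_2=1/\sqrt2$ for the original list.

## VI. Connections and discussion

### A. Discretization errors as penalties on the slacks

Summing (3b) over the steps gives
$$
\nabla\phi(x^k)=\nabla\phi(x^0)+t_kc+A^TE^k,\qquad t_k=\sum_{l<k}\tau_l,\quad E^k=\sum_{l<k}e^l\ge0.
$$
If $x^0$ is the analytic center, then $x^k$ maximizes $t_kc^Tx-\sum_aE_a^ks_a-\phi(x)$. The continuous flow has $E=0$ and an optimality gap of at most $m/t$. The discrete method instead carries penalties on the slacks that never decrease, and in our example they keep pace with $t_k$. Centering steps remove these penalties, which is why path-following methods are unaffected.

### B. Connections with other constructions

With $w_i=0$, constraints (4) form a Klee–Minty cube [17]. The coupling of polygons through their right-hand sides follows the deformed products of [18]. Redundant constraints were used to move the central path in [14]. Here polynomially many suffice, because the starter amplifies their effect exponentially.

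Repeatedly interrupting a slow improving move is also the principle behind Friedmann's lower bound for a history-based pivot rule [19]. In our setting, the weights play the role of the history, and the errors in (3b) provide the interruptions.

## VII. Concluding remarks

We have shown that affine scaling can require $2^{\Omega(n)}$ iterations on inputs of polynomial length, even from the analytic center and with step sizes for which convergence is guaranteed. The proof follows the barrier gradient and uses the sign of the error in its secant relation.

We have not tried to optimize the degree of the polynomial, which is very large. It remains to determine whether $O(n)$ constraints suffice, and whether the bound extends to rules whose step fractions tend to zero or one.

## Appendix

### A. Proof of Lemma 2

Since $Q_d=K^{6R}$ and $0\le w_i\le2r$, the terms $\gamma_j\sum_iQ_iw_i$ in (5) are at most $K^{8R}$ in absolute value. The floor and the clock constraints $0$ and $\pm(R+1)$ give $|u|\le2V$ and $|v_0|\le\frac72V$. The constraints $(\pm,0)$ then give $|v_i|\le\frac724^iV$ by induction. Hence the sum involving $v$ in (6), including its factor $V^{-2}$, is at most $V^{-1/2}$ in absolute value, and $-1\le\bar v\le2P^2$.

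The point with $u=-V$, $v=0$, $w_i=\bar w=1$, and $\bar v=P^2$ has all slacks at least $1/2$. We now check the pairs that are not neighbors.

*Bits:* For indices $j'<j<j''$ on one side, write $j=\lambda j'+(1-\lambda)j''$. Then
$$
\lambda s_{j'}+(1-\lambda)s_{j''}=s_j+(j-j')(j''-j)\ge1.
$$
If $w_i<1/2$ and $j\ge1$, then $s_j=s_0+j(j-w_i)\ge1/2$. If $w_i>2r-1/2$ and $j<r$, then $s_j=s_r+(r-j)(w_i-r-j)\ge1/2$. The slacks of the two bounds on $w_i$ sum to $2r$. Two slacks from opposite sides sum to at least $2(4^iV+v_{i-1})-2r^2\ge1$.

*Starter:* The same identities apply with $P$ in place of $r$. If the ceiling has slack below $1/2$, then $s_j\ge P^2-2$ for $0\le j\le P$.

*Clock:* Consecutive slopes differ by at least $K^{-2R}$. For $j'<j<j''$, a convex combination of $s_{j'}$ and $s_{j''}$ is at least
$$
V(\xi_j-\xi_{j'})(\xi_{j''}-\xi_j)-2K^{8R}\ge1.
$$
Suppose that the floor has slack below $1/2$. For $0\le j\le R$ and $\lambda=\xi_j/\xi_{R+1}$,
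$$
s_j\ge s_j-\lambda s_{R+1}\ge(1-\lambda)(-u-V\xi_j\xi_{R+1})-2K^{8R}\ge1.
$$
Negative $j$ are handled by symmetry. ∎

### B. Proof of Lemma 8

In this appendix, indices $0,\dots,P$ refer to the starter. The subscripts $-$ and $+$ denote the constraints $\bar w\ge0$ and $\bar w\le2P$. Let $\bar M=\sum_{j=0}^P\mu_j$, and call an index $j$ of largest weight the *leader*. We show that $\bar M$ reaches $H^d$ before $\bar k$.

*Initial weights:* At the analytic center, $A^T\mu=0$. The equation for $\bar v$ gives $\bar M\ge P^{20}/2$, because of the redundant copies. The equation for $\bar w$ gives $\mu_-=\mu_++\sum_jj\mu_j$. By Lemma 2, either $\mu_-\le2$ or every weight appearing with a nonzero coefficient on the right is at most $2$. In both cases, each side of this equation is at most $2P^2$. Thus at $x^0$ we have $\bar M\ge P^{20}/4$ and $\bar w\ge1/(4P^2)$, and the leader is $0$.

Let $\lambda=\tau H^{2d}$. The part of (7) that does not involve $\bar w$ varies by at most $H$. By (3a), the objective increases by at least $\beta^2/\tau$ in each step. Consequently,
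$$
\bar w\ge1/(5P^2)\ \text{ at every iterate},\qquad \sum_k\beta^2/\lambda_k\le3P. \tag{19}
$$

Follow the iteration until $\bar M\ge H^d$, or $\bar M<P^{19}$, or the leader is $P$. Before then, the ceiling and constraint $+$ are nonbasic. Each nonbasic starter constraint has $|p_a|\le16P^2$. The redundant copies together contribute $o(1)$ to both $\|p\|_1$ and $\|\rho\|_2^2$. The equation for $\bar v$ in (3a) gives $\sum_jp_j=-\tau V^2+O(P^2)$.

If $\{-,0\}$ is basic, the equation for $\bar w$ gives $p_-=-\lambda+O(P^4)$. By (19), $\lambda=O(P^5)$. If $\{j,j+1\}$ is basic, then
$$
p_{j+1}=\lambda+j\tau V^2+O(P^4),\qquad p_j=-p_{j+1}-\tau V^2+O(P^3). \tag{20}
$$

*Steps with $\lambda\le P^8$:* By (19), there are $O(P^9)$ such steps. Together they change $\bar M$, and each $\mu_j$, by at most $P^{18}$.

*Steps with $\lambda>P^8$:* Some pair $\{j,j+1\}$ is basic, and (20) gives $|p_j|,\,p_{j+1}\in[\lambda/2,2\lambda]$. Since $p_{j+1}\le\bar M<H^d$, we have $\tau\le2H^{-d}$ and $\sum_lp_l=O(P^2)$.

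We claim that $|\rho_j|$ or $|\rho_{j+1}|$ is at least $\beta/2$. Otherwise, these two slacks change by $\rho_a^2/|p_a|\le2P^{-8}$. All nonredundant starter slacks then change by $O(P^{-7})$, so the nonbasic ones contribute $o(1)$ to $\|\rho\|_2^2$. By (3a), the contribution of the main constraints equals
$$
\tau\big[(u^+-u)-(v_d^+-v_d)\big]-V^{-2}\Big(\sum_{l=0}^Pp_l\Big)\sum_{i=0}^dq_i(v_i^+-v_i),
$$
which is $o(1)$ by Lemma 2. Then $\|\rho\|_2^2\le\beta^2/2+o(1)$, contrary to Assumption 1.

The constraint with $|\rho_a|\ge\beta/2$ has $e_a\ge|p_a||\rho_a|/(1+|\rho_a|)\ge\beta\lambda/6$. Hence such a step increases $\bar M$ by at least $\beta\lambda/8$. It increases each weight $\mu_l$ by at most $2C\lambda$.

*Growth of $\bar M$:* The two cases show that $\bar M$ never falls below $P^{19}$. The leader has weight at least $\bar M/3$, so it had weight above $2$ one step earlier. By Lemma 2, the leader therefore moves by at most one per step.

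Consider the period from the first time the leader is $j$ to the first time it is $j+2$. Let $\bar M'$ be the value of $\bar M$ at its end. The weight $\mu_{j+2}$ rises from at most $2$ to at least $\bar M'/3$. So the steps with $\lambda>P^8$ in this period satisfy $2C\sum\lambda\ge\bar M'/4$. It follows that $\bar M$ grows by a factor of at least $1+\beta/(100C)$.

Since $P=d^{17}$ and $H^d=2^{d^{16}}$, the value $H^d$ is reached before the leader is $P$.

At $\bar k$, Lemma 2 gives $\bar M\le2(P+1)$. The multipliers of constraints $0,\dots,P$ always sum to at least $-V^2$. By (11), the steps before $\bar k$ have duration at least $(H^d-2\Delta)/V^2$, which is large. ∎
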